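\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ls}{\lesssim}
\newcommand{\td}{\widetilde}
\newcommand{\tn}{|\!|\!|}
\newcommand{\com}{\mathsf{com}}
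\newcommand{\dd}{\,\mathrm{d}}

\title[The dynamic $\Phi^4_3$ model on open sets]{The dynamic $\Phi^4_3$ model comes down from infinity on every open set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the dynamic $\Phi^4_3$ model with Dirichlet boundary condition on an arbitrary open subset of a three-dimensional torus or of $\R^3$. We prove an a priori bound which holds up to the boundary, and which depends neither on the initial condition nor on the open set. We also show that the regularised solutions, renormalised with the constants of the periodic problem, converge globally in time, uniformly in the open set. No regularity of the boundary is assumed. The method is a paracontrolled calculus in which the distance to the boundary is replaced by the square root of a Brownian exit time. Apart from the usual periodic diagrams, its only stochastic input is a Gaussian estimate.
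\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the dynamic $\Phi^4_3$ model in a three-dimensional open set $D$, with Dirichlet boundary condition. The formal equation is
\begin{equation}\label{e:formal}
\left\{
\begin{array}{ll}
\partial_t X=\Delta X-X^3+mX+\xi & \text{on } \R_+\times D,\\
X=0 & \text{outside } D,\\
X(0,\cdot)=X_0 & \text{in } D,
\end{array}\right.
\end{equation}
with $\xi$ a space-time white noise and $m\in\R$. When $D$ is the whole torus $\T=(\R/2\mathbb Z)^3$, Mourrat and Weber \cite{MW} proved a bound on $X$ which is uniform over $X_0$. We remove the assumption on $D$. Theorem~\ref{t:main} below constructs the solution for every open set, and gives in particular, for $\al,\be\in(\frac12,\frac23)$ and $p<\infty$,
\begin{equation}\label{e:headline}
\sup_{D\subseteq\T\text{ open}}\ \E\Big[\sup_{0<t\le1}\ \sup_{X_0\in\B^{-\al}}\big(\sqrt t\,\|X(t)\|_{\B^{-\be}}\big)^p\Big]<\infty .
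\end{equation}
Here $\B^{-\al}$ is the Besov--H\"older space of regularity $-\al$ on $\T$, so the norm includes the behaviour of $X$ at the boundary. The estimate of \cite{MW} is the case $D=\T$. The boundary of $D$ may be fractal, or have positive Lebesgue measure. A local version of \eqref{e:headline} holds for all open subsets of $\R^3$, bounded or not.

\smallskip

Without a boundary, the equation is by now well understood. Local solutions were constructed by Hairer \cite{Hairer}, and by Catellier and Chouk \cite{CC} with the paracontrolled calculus of \cite{GIP}. After \cite{MW}, Gubinelli and Hofmanov\'a \cite{GH} treated the full space, and Jagannath and Perkowski \cite{JP} found a short proof of global existence on the torus. Moinat and Weber \cite{Moinat} obtained a bound which is local in space and time. This bound was extended to the whole subcritical regime in \cite{CMW} and to general coercive equations by Chevyrev and Gubinelli \cite{CG}, and it underlies the tail estimates of \cite{HS}. These local bounds apply inside any domain and for any boundary condition. For this very reason they diverge like $\mathrm{dist}(x,\partial D)^{-1}$, which is not integrable even across a flat boundary.

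\smallskip

Less is known at the boundary. The closest earlier work is that of Gerencs\'er and Hairer, who developed regularity structures with boundary singularities in \cite{GeHa1}. In \cite{GeHa2} they showed that the regularisations of \eqref{e:formal} converge up to a random positive time when $D$ is a cube. Their analysis uses weights given by the distance to the faces and edges, and the explicit form of the heat kernel. We are not aware of a published bound of the type \eqref{e:headline} for a domain with boundary, even a cube, nor of a solution theory for general open sets, even for short times.

\subsection{Formal analysis of the boundary layer}

Let $Z$ solve the linear equation on the whole torus. Outside $D$ we have $X-Z=-Z$, which has regularity just below $-\frac12$. At distance $d$ from a smooth boundary, we therefore expect $X-Z$ to be of size about $d^{-1/2}$. The non-linearity then creates source terms of size about $d^{-3/2}$. These are not integrable. However, the Dirichlet heat flow in a smooth domain maps $d^{-a}$ to a bounded function for every $a<2$, so there is room to spare.

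For a general open set, the Euclidean distance is the wrong quantity. Removing a fine grid of points from $D$ makes it small everywhere, and does not change the heat flow. We use instead the random length $\sqrt\tau$, where $\tau$ is the exit time from $D$ of a Brownian motion $W$ started at $x$, and we replace $d^{-a}$ by $\bE_x[\tau^{-a/2}]$. The property we need now holds for every $D$, since the Markov property gives
\[
\bE_x\int_0^\tau \bE_{W_s}[\tau^{-a/2}]\dd s=\bE_x\int_0^\tau(\tau-s)^{-a/2}\dd s=\frac{2}{2-a}\,\bE_x[\tau^{1-a/2}]\qquad(a<2).
\]
These weights can be multiplied, by H\"older's inequality. Replacing $\tau$ by $\tau\wedge t$ takes care of the singularity at the initial time as well.

\subsection{Renormalised equation}

Let $\M$ be $\R^3$ or a torus $(\R/L\mathbb Z)^3$ with $L\ge2$, and let $D\subseteq\M$ be open. We write $P_t=e^{t\Delta}$, and $p_t$ for its kernel. Under $\bP_x$, the process $W$ is a Brownian motion with generator $\Delta$ started at $x$. We set
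\[
\tau=\tau_D=\inf\{s\ge0: W_s\notin D\},\qquad P^D_tf(x)=\bE_x[f(W_t);\,t<\tau].
\]
We use the standard facts that $P^D_t$ is the semigroup of the form $\int|\nabla f|^2$ on $H^1_0(D)$, and that its kernel is symmetric and given by
\begin{equation}\label{e:hunt}
p_t^D(x,y)=p_t(x-y)-\bE_x[p_{t-\tau}(W_\tau-y);\,\tau<t],
\end{equation}
see \cite[Chapter 1]{Sznitman}. All functions are Borel, and $\|\cdot\|_\infty$ is the supremum norm. We define
\begin{gather*}
\cI F(t)=\int_0^tP_{t-s}F(s)\dd s,\qquad \cI^DF(t)=\int_0^tP^D_{t-s}F(s)\dd s,\\
\cH^Dg(t,x)=\bE_x[g(t-\tau\wedge t,W_{\tau\wedge t})].
\end{gather*}
Thus $\cH^Dg$ solves the heat equation in $D$, with the initial and boundary values of $g$. By the strong Markov property,
\begin{equation}\label{e:ID}
\cI^DF=\cI F-\cH^D\cI F .
\end{equation}

Let $(\Delta_j)_{j\ge-1}$ be the Littlewood--Paley blocks of \cite{BCD}, and $S_j=\sum_{i<j}\Delta_i$. For $j\ge0$, the symbol of $\Delta_j$ is supported in $\{\frac34 2^j\le|\cdot|\le\frac83 2^j\}$, and that of $S_j$ in $\{|\cdot|\le\frac43 2^j\}$. The space $\B^\be$ is the closure of $C_b^\infty$ for the norm $\sup_j2^{j\be}\|\Delta_jf\|_\infty$. We write
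\[
f\prec g=g\succ f=\sum_jS_{j-1}f\,\Delta_jg,\qquad f\circ g=\sum_{|i-j|\le1}\Delta_if\,\Delta_jg,
\]
and $f\succcurlyeq g=f\succ g+f\circ g$.

The diagrams we need are those of the periodic problem on $\T$. Let $C^{(1)},C^{(2)}$ be constants, and let $Z,Y,\Theta\in C([0,1],C^\infty(\T))$ satisfy
\[
(\partial_t-\Delta+1)\Theta=Z_2:=Z^2-C^{(1)},\qquad(\partial_t-\Delta+1)Y=Z_3:=Z^3-3C^{(1)}Z .
\]
We put
\[
Z_{31}=Y\circ Z,\qquad Z_{32}=Y\circ Z_2-3C^{(2)}Z,\qquad Z_{22}=\Theta\circ Z_2-C^{(2)} .
\]
Throughout the paper we fix $\al\in(\frac12,\frac23)$ and $\eps=\frac1{10}(\al-\frac12)$. We denote by $\bZ$ the collection of diagrams in the following table.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{cccccccc}
\toprule
diagram&$Z$&$Z_2$&$Y$&$\Theta$&$Z_{31}$&$Z_{32}$&$Z_{22}$\\
\midrule
regularity&$-\frac12-\eps$&$-1-\eps$&$\frac12-\eps$&$1-\eps$&$-\eps$&$-\frac12-\eps$&$-\eps$\\
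\bottomrule
\end{tabular}
\end{center}
The norm $\|\bZ\|$ is the sum of the corresponding Besov norms, taken uniformly in time, and of the norm of $Y$ in $C^{1/8}([0,1],L^\infty)$. The renormalised non-linearity is
\[
\cN(X)=-X^3+(m+3C^{(1)}-9C^{(2)})X .
\]

Fix a smooth even function $\rho$ of integral one, supported in the unit ball. For $\de\in(0,\frac1{10}]$, let $\xi_\de$ be the spatial convolution of $\xi$ with $\rho_\de=\de^{-3}\rho(\cdot/\de)$, and let $\xi_0=\xi$. On $\T$, take for $Z$ the stationary solution of $(\partial_t-\Delta+1)Z=\xi_\de$, take $Y$ and $\Theta$ stationary, and let $C_\de^{(1)}=\E[Z^2]$ and $C^{(2)}_\de=\E[\Theta\circ Z_2]$. Call the resulting collection $\bZ_\de$. We use the following known result as an input; see \cite{CC,MWX} and \cite[Sections 1.2 and 1.3]{MW}. For every $p<\infty$,
\begin{equation}\label{e:diagrams}
\sup_\de\E\|\bZ_\de\|^p<\infty,\quad\text{and}\quad\|\bZ_\de-\bZ_{\de'}\|\xrightarrow[\de,\de'\to0]{}0\ \text{ in probability},
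\end{equation}
with a limit that does not depend on $\rho$.

We use these same constants for every $\M$ and $D$, and study
\begin{equation}\label{e:eq}
(\partial_t-\Delta)X_\de=\cN(X_\de)+\xi_\de\ \text{ in }D,\qquad X_\de=0\ \text{ outside }D .
\end{equation}
To give this a meaning on a general open set, let
\[
Z^D_\de(t)=\int_0^tP^D_{t-s}\,\xi_\de(\mathrm ds).
\]
For $\de>0$, the field $Z_\de^\M$ is continuous and grows at most polynomially. We always use the version $Z^D_\de=Z^\M_\de-\cH^DZ_\de^\M$, which is provided by \eqref{e:hunt}.

Let $I$ be $(0,1]$ or $[0,1]$, let $O\subseteq\M$ be open, and let $f,F$ be locally bounded on $I\times O$. We say that \emph{$f$ solves the Dirichlet problem with source $F$ on $I\times O$} if $f$ vanishes outside $D$ and
\begin{equation}\label{e:mild}
f=\cH^{D\cap B}f+\cI^{D\cap B}F\qquad\text{on }[s,1]\times B
\end{equation}
for every $s\in I$ and every ball $B\Subset O$ of radius at most $\frac12$. In \eqref{e:mild} the origin of time is moved to $s$. A \emph{solution of \eqref{e:eq} on $I\times O$} is a function $X_\de$ such that $X_\de-Z^D_\de$ solves the Dirichlet problem with source $\cN(X_\de)$. This is the usual mild formulation, localised by the strong Markov property. It imposes nothing on $\partial O$, at infinity, or at $t=0$ if $I=(0,1]$. If $I=[0,1]$ and $X_\de(0)$ agrees in $D$ with a bounded function $X_0$, we write
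\begin{equation}\label{e:defR}
X_\de(t)=Z^D_\de(t)+P^D_tX_0+R_\de(t).
\end{equation}

\subsection{Main result}

In the following statement, expectations and probabilities of uncountable suprema are understood as outer ones.

\begin{thm}[a priori bound and global convergence]\label{t:main}
Let $m\in\R$, $\al\in(\frac12,\frac23)$, $\be>\frac12$ and $p<\infty$.

\emph{(1)} There exists $C<\infty$, depending only on $m$, $p$ and $\rho$, with the following property. For every $\M$, every open $D\subseteq\M$, every $x_0\in\M$ and every $\de$, there is a random variable $\mathcal K$ with $\E[\mathcal K^p]\le C$ such that every solution of \eqref{e:eq} on $(0,1]\times B(x_0,\frac12)$ satisfies
\begin{equation}\label{e:main1}
|X_\de-Z^D_\de|(t,x)\le\frac C{\sqrt t}+\mathcal K\qquad\big(0<t\le1,\ |x-x_0|\le\tfrac1{10}\big).
\end{equation}

\emph{(2)} Almost surely, \eqref{e:eq} has a unique solution on $[0,1]\times\M$ for every bounded $X_0$, and the terms of \eqref{e:defR} extend by continuity to $X_0\in\B^{-\al}(\M)$ for $t>0$. There is a locally bounded random function $R$, continuous in $X_0$ and independent of the choice of $\rho$, such that for all $A,\eta>0$,
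\[
\lim_{\de\to0}\ \sup_{\M,D,x_0}\ \mathbb P\Big[\sup_{\|X_0\|_{\B^{-\al}}\le A}\ \sup_{[0,1]\times B(x_0,1)}|R_\de-R|>\eta\Big]=0 .
\]

\emph{(3)} Let $\chi_0$ be smooth and supported in $B(0,\frac1{10})$, and let $\chi=\chi_0(\cdot-x_0)$. Then $\chi Z^D_\de\to\chi Z^D_0$ in $L^p(\Omega,C([0,1],\B^{-\be}))$, uniformly in $\M,D,x_0$. The limit $X(t)=Z^D_0(t)+P^D_tX_0+R(t)$ of $X_\de(t)$ satisfies \eqref{e:main1} with $\de=0$, and
\begin{equation}\label{e:main3}
\sup_{\M,D,x_0}\ \E\Big[\sup_{0<t\le1}\ \sup_{X_0\in\B^{-\al}}\big(\sqrt t\,\|\chi X(t)\|_{\B^{-\be}}\big)^p\Big]<\infty .
\end{equation}
\end{thm}

A partition of unity turns \eqref{e:main3} into \eqref{e:headline}, on any fixed torus. The time horizon $1$ can be replaced by any finite one, at the cost of changing the constants. Moreover, $X_\de(s+\cdot)$ is a solution for the shifted noise, so the bounds hold on every interval $(s,s+1]$ with the same constants.

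Suppose that $\M$ is a torus, which covers every bounded open subset of $\R^3$. The convergence in (2) is uniform on bounded sets of initial data, so the flow property passes to the limit. Hence $X$ is a Feller process on $\B^{-\al}$. By \eqref{e:main3} with $\be<\al$, the laws of $X(t)$, $t\ge1$, are tight. The Krylov--Bogoliubov argument proposed in \cite{MW} thus yields an invariant probability measure for every $D$, with moments in $\B^{-\be}$ bounded uniformly over $D\subseteq\M$.

\begin{rem}
The boundary condition survives in the limit in a pointwise sense. By \eqref{e:mild}, $R_\de(t,x)$ tends to zero as $x$ tends to any boundary point which is regular for Brownian motion. Since the convergence in (2) is uniform, the same is true of $R$.
\end{rem}

\begin{rem}
We claim nothing new when $D=\M$, or far from the boundary. There the bounds of \cite{Moinat} have a better dependence on the diagrams than ours. We treat only the Dirichlet condition. Neumann and Robin conditions require a divergent boundary counterterm already in the cube \cite{GeHa2}.
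\end{rem}

\subsection{Sketch of proof and organisation of the paper}

Section~\ref{s:spaces} introduces the weights, and norms which compare $u(t)$ with $P_hu(t-h)$. For a bounded solution of the heat equation in $D$, this difference is controlled by the probability of leaving $D$ before time $h$. This replaces boundary regularity theory.

In Section~\ref{s:local} we solve the equation for short times, using the splitting $v+w$ of \cite{MW}. The irregular part $v$ is defined with the heat flow of the whole torus, and $w$ restores the boundary condition. The products which are not paraproducts are bounded pointwise by weights of order $a<2$. The required product and commutator estimates are proved in Appendix~\ref{s:app}.

Section~\ref{s:linear} shows that $Z^D_\de-Z$ belongs to our spaces. The point is that a certain standard deviation is bounded by the \emph{first power} of an exit probability. This uses the square integrability of the Green function near its pole in dimension three.

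The sign of the cubic term enters in Section~\ref{s:cubic}. We follow the scaling strategy of Chevyrev and Gubinelli \cite{CG}: near a point where the solution is large, it is close to a solution without noise. A martingale argument shows that the boundary does not spoil the resulting decay. In Section~\ref{s:conc} we cover $\M$ by charts and conclude.

\section{Weighted spaces and the heat flow}\label{s:spaces}

In this section we set up the function spaces and estimate the operators $\cH^D$, $\cI$ and $\cI^D$. Until Section~\ref{s:conc}, we take $D\subseteq\T$ unless stated otherwise. Functions are defined for $t\in[0,T]$, where $T\le\ell^2\le1$. Implicit constants may depend on $m$, $\rho$ and the exponents, but \emph{never on $D$, $\de$, $T$ or $\ell$}.

For $r\ge0$, $a\in[0,2]$ and $t>0$, we define
\[
d_r=\big(t\wedge\inf\{s\ge r^2:W_s\notin D\}\big)^{1/2},\qquad M^r_a(t,x)=\bE_x[d_r^{-a}],\qquad M_a=M_a^0 .
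\]
The weight $M_a^r$ is at least $1$, and decreases when $r$, $t$ or $D$ increases. We use without further mention that
\[
d_0\vee(r\wedge\sqrt t)\le d_r\le\sqrt t,\qquad t^{-b/2}M_a^r\le M^r_aM^r_b\le M^r_{a+b}.
\]
We write $\square_hu(t)=u(t)-P_hu(t-h)$. For $\ga\in(0,\frac54]$, let $\|u\|_\ga$ be the least $N$ such that
\begin{align}
\|P_{r^2}u(t)\|_\infty&\le Nr^{-\al}&&(0<r^2\le t),\label{e:norm1}\\
|P_{r^2}\square_hu(t)|(x)&\le Nr^\ga M^r_{\al+\ga}(t,x)&&(0<h\le r^2\le t/2,\ x\in\T).\label{e:norm2}
\end{align}
Informally, $u$ has regularity $\ga$ inside $D$, and a singularity of order $\al$ at the parabolic boundary. The norm increases with $\ga$. It does not increase when $D$ is replaced by a smaller set, or when the origin of time is moved forward. We also set
\[
\tn u\tn_\ga=\|u\|_\ga+\ell^\al\|u\|_\infty,\qquad
[F]_{\be,a}=\sup_{0<r^2\le t\le T}\ \sup_{x\in\T}\frac{r^\be|P_{r^2}F(t)|(x)}{M^r_a(t,x)} .
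\]

\begin{prop}[heat flow estimates]\label{p:heat}
Let $X_0$, $g$ and $F$ be bounded functions.
\begin{enumerate}
\item We have $\|P_\cdot X_0\|_{5/4}+\|P^D_\cdot X_0\|_{5/4}\ls\|X_0\|_{\B^{-\al}}$.
\item We have $\tn\cH^Dg\tn_{5/4}\ls\ell^\al\|g\|_\infty$.
\item If $a<2$ and $|F|\le M_a$ almost everywhere, then $\tn\cI^DF\tn_{5/4}\ls\ell^{\al+2-a}$.
\item If $\be\ge0$, $a+\be<2$ and $\ga\le2-\be$, then
\[
\tn\cI F\tn_\ga+\tn\cI^DF\tn_\ga\ls\ell^{\al+2-a-\be}[F]_{\be,a}.
\]
\end{enumerate}
\end{prop}

The proof rests on two lemmas. We put $\omega_h(t,x)=\bE_x[1\wedge(h/d_0^2)]$, so that
\begin{equation}\label{e:kill}
\bP_x[\tau\le h]\le\omega_h(t,x),\qquad|(P_h-P^D_h)f|\le\omega_h\|f\|_\infty .
\end{equation}

\begin{lem}[properties of the weights]\label{l:weights}
For $r,r'>0$,
\begin{equation}\label{e:temperate}
M^r_a(t',y)\ls\Big(1+\frac{r'+|x-y|}r\Big)^5\Big(1+\frac t{t'}\Big)M^{r'}_a(t,x).
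\end{equation}
Moreover,
\begin{align}
P_{r^2}\omega_h(t,\cdot)&\le2r^2M^r_2(t,\cdot)&&(h\le r^2),\label{e:omega}\\
\int_0^hP^D_sM_a(t-s,\cdot)\dd s&\ls t^{1-a/2}\omega_h(t,\cdot)&&(h\le t,\ a<2).\label{e:kato}
\end{align}
\end{lem}

\begin{proof}
We view functions on $\T$ as periodic functions on $\R^3$. By the Markov property,
\begin{equation}\label{e:markov}
M^r_a(t',y)=\int_{\R^3}p_{r^2}(y-z)\,\bE_z\big[((r^2+\tau)\wedge t')^{-a/2}\big]\dd z .
\end{equation}
Let $b=2r+r'+|x-y|$. Then $p_{r^2}(y-z)\ls(b/r)^3p_{b^2}(x-z)$ and
\[
(b^2+\tau)\wedge t\le(b/r)^2(1+t/t')\big((r^2+\tau)\wedge t'\big).
\]
As $M^b_a\le M^{r'}_a$, this gives \eqref{e:temperate}. The bound \eqref{e:omega} follows from \eqref{e:markov} and $(r^2+\tau)\wedge t\le2(r^2\vee d_0^2)$. Finally, by the Markov property, the left side of \eqref{e:kato} at $x$ equals
\[
\bE_x\int_0^{h\wedge d_0^2}(d_0^2-s)^{-a/2}\dd s\ls\bE_x\big[d_0^{2-a}\big(1\wedge(h/d_0^2)\big)\big].\qedhere
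\]
\end{proof}

The second lemma is a weighted energy estimate of the kind used in \cite{Grigoryan}.

\begin{lem}\label{l:initial}
Uniformly over $\M$, open $D\subseteq\M$, bounded $X_0$ and $t\le1$,
\[
\|P^D_tX_0\|_\infty\ls t^{-\al/2}\|X_0\|_{\B^{-\al}} .
\]
\end{lem}

\begin{proof}
Fix $x\in D$, and let $q=p^D_t(x,\cdot)=P^D_{t/2}\,p^D_{t/2}(x,\cdot)$. By the spectral theorem and $p^D\le p$, we have $q\in H_0^1(D)$ and $\|\Delta q\|_{L^2(D)}\ls t^{-7/4}$. Let $\psi(y)=(1+|y-x|/\sqrt t)^2$. Testing $\Delta q$ against $(\psi\wedge n)^2q$ and letting $n\to\infty$, we obtain
\[
\|\psi\nabla q\|_{L^2}^2\ls\|\psi^2q\|_{L^2}\|\Delta q\|_{L^2(D)}+\|q\nabla\psi\|^2_{L^2}\ls t^{-5/2}.
\]
Since $\|\psi^{-1}\|_{L^2}\ls t^{3/4}$, it follows that $\|\nabla q\|_{L^1(\M)}\ls t^{-1/2}$. Also $\|q\|_{L^1}\le1$. Hence $\|\Delta_jq\|_{L^1}\ls1\wedge(2^{-j}t^{-1/2})$, and
\[
|\langle q,X_0\rangle|\ls\|X_0\|_{\B^{-\al}}\sum_j2^{j\al}\|\Delta_jq\|_{L^1}\ls t^{-\al/2}\|X_0\|_{\B^{-\al}}.\qedhere
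\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:heat}]
We first note a criterion. If $|u(t)|\le t^{-\al/2}$, and $|\square_hu(t)|\le t^{-\al/2}\omega_h$ for $h\le t/2$, then $\|u\|_{5/4}\le2$. This follows from \eqref{e:omega}, since $t^{-\al/2}r^2M_2^r\le r^{5/4}M^r_{\al+5/4}$ for $r^2\le t$.

(1) For $u=P_\cdot X_0$ we have $\square_hu=0$. For $u=P^D_\cdot X_0$ we have $\square_hu(t)=(P^D_h-P_h)u(t-h)$. The criterion applies by \eqref{e:kill} and Lemma~\ref{l:initial}.

(2) For $u=\cH^Dg$, the Markov property gives
\[
u(t,x)=P^D_hu(t-h)(x)+\bE_x[g(t-\tau,W_\tau);\,\tau\le h].
\]
Thus $|u|\le\|g\|_\infty$ and $|\square_hu|\le2\omega_h\|g\|_\infty$. We apply the criterion, using $1\le\ell^\al t^{-\al/2}$.

(3) Let $u=\cI^DF$. By \eqref{e:kato} with $h=t$, we have $\|u\|_\infty\ls\ell^{2-a}$. Moreover,
\[
\square_hu(t)=(P^D_h-P_h)u(t-h)+\int_0^hP^D_sF(t-s)\dd s ,
\]
so $|\square_hu|\ls\ell^{2-a}\omega_h$ by \eqref{e:kill} and \eqref{e:kato}. We apply the criterion again.

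(4) Assume $[F]_{\be,a}=1$. Since $M^r_a\le r^{-a}$ for $r^2\le t$, we have
\[
\|P_{t-s}F(s)\|_\infty\le(s\wedge(t-s))^{-(a+\be)/2}.
\]
Therefore $\|\cI F\|_\infty\ls\ell^{2-a-\be}$, which also controls \eqref{e:norm1}. For $h\le r^2\le t/2$, \eqref{e:temperate} gives
\[
|P_{r^2}\square_h\cI F(t)|\le\int_0^hP_s|P_{r^2}F(t-s)|\dd s\ls r^{2-\be}M^r_a\le\ell^{\al+2-a-\be}\,r^\ga M^r_{\al+\ga},
\]
where the last step uses $r\le d_r\le\ell$. The bound on $\cI^DF$ follows from \eqref{e:ID} and (2).
\end{proof}

\section{Local existence and stability}\label{s:local}

This section is deterministic. Given diagrams $\bZ$ and a bounded function $\Lambda$, which plays the role of the linear solution, we solve
\begin{equation}\label{e:fix}
R=\cI^D\cN(\Lambda+R)\qquad\text{on }[0,T]\times\T .
\end{equation}
We keep track of the powers of $\ell$, because the result will be applied to data of the critical size $\ell^{-1}$.

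\begin{thm}\label{t:local}
There exist $\eta_0\in(0,\frac12]$ and $C<\infty$, depending only on $m$ and $\al$, such that the following holds. Let $0<\eta\le\eta_0$ and $1\le K\le A$, and assume that
\begin{equation}\label{e:small}
\|\bZ\|\le K,\qquad\|\Lambda-Z\|_{5/4}\le A,\qquad\ell^{1-\al}A\le\eta,\qquad K^3\ell^{2/5}\le\eta^4 .
\end{equation}
Then \eqref{e:fix} has a unique bounded solution.

\emph{(1)} If $(\bZ',\Lambda')$ also satisfies \eqref{e:small}, possibly with other renormalisation constants, then for some $C_A$ depending only on $A$, $m$ and $\al$,
\[
\ell^\al\|R-R'\|_\infty\le C\eta^2\|(\Lambda-Z)-(\Lambda'-Z')\|_{5/4}+C_A\|\bZ-\bZ'\| .
\]

\emph{(2)} If $g$ is a bounded function and $\|\Lambda-Z-g\|_{5/4}\le K\le\eta^4A$, then
\[
\ell^\al\|R+\cI^D(g^3)\|_\infty\le C\eta^4A .
\]
\end{thm}

\begin{proof}
Uniqueness follows from Gronwall's lemma, since $\cN$ is a polynomial.

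\smallskip
\emph{Step 1.} We rewrite the equation as a system. We have $\cI Z_3=Y-P_\cdot Y(0)+\cI Y$. Hence $\cI Z_3$ and $\cI^DZ_3$ are linear in $Y$, and bounded by a constant times $K$. Set
\[
u_0=\Lambda-Z+Y-\cI^DZ_3=(\Lambda-Z)+P_\cdot Y(0)-\cI Y+\cH^D\cI Z_3 .
\]
By Proposition~\ref{p:heat},
\begin{equation}\label{e:u0}
\|u_0-(\Lambda-Z)\|_{5/4}\ls K .
\end{equation}
For bounded functions $v,w$, let $u=u_0+v+w$ and $U=u-Y$. Define
\[
\com(U)=\cI(U\prec Z_2)\circ Z_2-U\,(\cI Z_2\circ Z_2),\qquad\zeta=(P_\cdot\Theta(0)-\cI\Theta)\circ Z_2 .
\]
Then $\cI Z_2\circ Z_2=Z_{22}+C^{(2)}-\zeta$. Estimating $P_t\Theta(0)-\cI\Theta(t)$ in $\B^{1+3\eps}$ shows that $|\zeta(t)|\ls K^2t^{-2\eps}$. Consider the map $\Psi(v,w)=(\hat v,\hat w)$ given by
\[
\hat v=-3\,\cI(U\prec Z_2),\qquad\hat w=-\cH^D\hat v+\cI^DG,
\]
where
\begin{align*}
G&=-u^3-3v\succ Z_2-3(u_0+w)\succcurlyeq Z_2+9\,\com(U)-9\zeta U+a_0+a_1u+a_2u^2,\\
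a_0&=m(Z-Y)+Y^3-3ZY^2+3Y\succ Z_2+3Z_{32}-9YZ_{22},\\
a_1&=m+6ZY-3Y^2+9Z_{22},\qquad a_2=3Y-3Z .
\end{align*}
At a fixed point of $\Psi$, we have $v\circ Z_2=-3\,\com(U)-3U(Z_{22}+C^{(2)}-\zeta)$. We insert this identity and
\[
UZ_2=U\prec Z_2+v\succ Z_2+v\circ Z_2+(u_0+w)\succcurlyeq Z_2-Y\succ Z_2-Y\circ Z_2
\]
into
\[
\cN(Z+U)=-Z_3-3UZ_2-3ZU^2-U^3+(m-9C^{(2)})(Z+U).
\]
The constant $C^{(2)}$ disappears, and we get $\cN(Z+U)=-Z_3-3U\prec Z_2+G$. Put $R=v+w-\cI^DZ_3$. Then $Z+U=\Lambda+R$, and $R$ solves \eqref{e:fix} by \eqref{e:ID}.

The coefficients are treated as in \cite[Section 1.2]{MW}. We write $ZY=Y\prec Z+Y\succ Z+Z_{31}$ and
\[
Y^2\circ Z=(Y\circ Y)\circ Z+2YZ_{31}+2\big[(Y\prec Y)\circ Z-Y(Y\circ Z)\big].
\]
By \cite[Lemma 2.4]{GIP}, the bracket is given by a bounded trilinear map from $\B^{\frac12-\eps}\times\B^{\frac12-\eps}\times\B^{-\frac12-\eps}$ to $\B^{\frac12-3\eps}$. With the usual paraproduct estimates, each $a_i$ is thus a sum of bounded multilinear expressions in $\bZ$, of degree at most three, with values in $C([0,T],\B^{-3/5})$.

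\smallskip
\emph{Step 2.} We show that $\Psi$ is a contraction of the ball $\tn v\tn_{3/4}+\tn w\tn_{5/4}\le A$. Since $|\square_hY|\ls Kh^{1/8}$, on this ball we have
\[
\|u_0+w\|_{5/4}+\|u\|_{3/4}+\|U\|_{1/4}\ls A .
\]
In the table below, the middle column follows from Lemma~\ref{l:blocks} and Propositions~\ref{p:products} and~\ref{p:com}. The last column is the resulting contribution to $\tn\hat v\tn_{3/4}+\tn\hat w\tn_{5/4}$, given by Proposition~\ref{p:heat}. Constants are omitted, and each $a_iu^i$ is the sum of two parts.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
\toprule
term $F$&bound&contribution\\
\midrule
$U\prec Z_2$&$[F]_{1+\eps,\al}\ls KA$&$\ell^{1-\eps}KA$\\
$v\succ Z_2$&$[F]_{\frac14+\eps,\al+\frac34}\ls KA$&$\ell^{1-\eps}KA$\\
$(u_0+w)\succcurlyeq Z_2$&$|F|\ls KA\,M_{\al+1+\eps}$&$\ell^{1-\eps}KA$\\
$\com(U)$, $\zeta U$&$|F|\ls K^2A\,M_{\al+4\eps}$&$\ell^{2-4\eps}K^2A$\\
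$a_iu^i$, first part&$[F]_{\frac35,i\al}\ls K^3A^i$&$\ell^{\frac75+(1-i)\al}K^3A^i$\\
$a_iu^i$, second part&$|F|\ls K^3A^i\,M_{i\al+\frac35}$&$\ell^{\frac75+(1-i)\al}K^3A^i$\\
$u^3$&$|F|\ls A^3M_{3\al}$&$\ell^{2-2\al}A^3$\\
\bottomrule
\end{tabular}
\end{center}
Proposition~\ref{p:heat} applies because $\al+1+\eps$, $2\al+\frac35$ and $3\al$ are less than $2$. In the first line we use part (4) with $\ga=\frac34$ for $\hat v$, and then part (2) for $\cH^D\hat v$.

By \eqref{e:small}, the last contribution is at most $\eta^2A$, and all others are at most $\eta^4A$. For the quadratic term, note that $\ell^{7/5-\al}A=\ell^{2/5}\,\ell^{1-\al}A$. All the estimates are multilinear. They therefore also show that $\Psi$ is Lipschitz in $(v,w)$ and in $u_0$ with constant $C\eta^2$, and Lipschitz in $\bZ$ with a constant $C_A$. For $\eta_0$ small, we obtain a fixed point with
\begin{equation}\label{e:vw}
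\tn v\tn_{3/4}+\tn w\tn_{5/4}\ls\eta^2A .
\end{equation}
Since $u_0-(\Lambda-Z)$ and $\cI^DZ_3$ are linear in $Y$, we also obtain statement (1).

\smallskip
\emph{Step 3.} Under the assumptions of (2), Step 2 and $|\cI^DZ_3|\ls K$ give $\ell^\al\|R+\cI^D(u^3)\|_\infty\ls\eta^4A$. By \eqref{e:u0} and \eqref{e:vw}, $\|u-g\|_{3/4}\ls\eta^2A$. Lemma~\ref{l:blocks} then yields $|u^3-g^3|\ls\eta^2A^3M_{3\al}$. By Proposition~\ref{p:heat},
\[
\ell^\al\|\cI^D(u^3-g^3)\|_\infty\ls\eta^2\ell^{2-2\al}A^3\le\eta^4A.\qedhere
\]
\end{proof}

\section{A priori estimate on the linear solution}\label{s:linear}

We now show that $\Lambda=Z^D_\de$ is an admissible datum in Theorem~\ref{t:local}. Let $T=1$ and $H_\de=Z^\T_\de-Z^D_\de$. If $Z$ is the first diagram of $\bZ_\de$, then $Z^D_\de-Z=-H_\de-P_\cdot Z(0)+\cI Z$. By Proposition~\ref{p:heat},
\begin{equation}\label{e:datum}
\|Z^D_\de+P^D_\cdot X_0-Z\|_{5/4}\ls\|H_\de\|_{5/4}+\|\bZ_\de\|+\|X_0\|_{\B^{-\al}} .
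\end{equation}
By linearity, the same bound holds for differences.

\begin{thm}\label{t:linear}
For every $\be>\frac12$ there exists $\theta>0$ such that, for every $p<\infty$ and uniformly over open $D\subseteq\T$ and $\de\in[0,\frac1{10}]$,
\begin{align}
\E\|Z^D_\de\|^p_{C^\theta([0,1],\B^{-\be})}&\ls1,&\E\|Z^D_\de-Z_0^D\|^p_{C^\theta([0,1],\B^{-\be})}&\ls\de^{\theta p},\label{e:lin1}\\
\E\|H_\de\|_{5/4}^p&\ls1,&\E\|H_\de-H_0\|^p_{5/4}&\ls\de^{\theta p}.\label{e:lin2}
\end{align}
\end{thm}

The main ingredient is the following bound on the part of the heat kernel which has met the boundary.

\begin{lem}\label{l:green}
Let $x\in\T$, $0<r^2\le t\le1$ and $\phi=p_{r^2}(x-\cdot)$. For $h\le r^2$ and $s\in[0,1]$,
\[
\|P_s(P_h-P^D_h)\phi\|_{L^2}\ls(s+r^2)^{-3/4}\,r^2M^r_2(t,x).
\]
\end{lem}

\begin{proof}
Put $q_s=(P_s-P^D_s)\phi\ge0$, $\lambda=r^{-2}$ and $F=\lambda\int_0^\infty e^{-\lambda s}q_s\dd s$. For $s\le r^2$ we have $\phi\le2^{3/2}P_s\phi$, and therefore
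\[
q_h\ls(P_h-P^D_h)P_s\phi\le q_{h+s}.
\]
Averaging over $s\in[0,r^2]$ gives $q_h\ls F$. By the symmetry of $P^D_s$ and \eqref{e:omega},
\[
\|F\|_{L^1}=\int\phi(y)\,\bE_y[e^{-\lambda\tau}]\dd y\le P_{r^2}\omega_{r^2}(t,\cdot)(x)\le2r^2M^r_2(t,x).
\]
Next, $P_{s'}q_s\le q_{s+s'}$, so that $e^{-\lambda s'}P_{s'}F\le F$ for all $s'>0$. It follows that $\mu=(\lambda-\Delta)F$ is a non-negative measure. Its mass is $\lambda\|F\|_{L^1}$. Writing $F=\int_0^\infty e^{-\lambda s'}P_{s'}\mu\dd s'$, we conclude that
\[
\|P_sF\|_{L^2}\ls\lambda\|F\|_{L^1}\int_0^\infty e^{-\lambda s'}\big(1+(s+s')^{-3/4}\big)\dd s'\ls(s+r^2)^{-3/4}\|F\|_{L^1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:linear}]
\emph{Step 1.} For $\phi\in L^2$, we have
\begin{align}
\E\langle Z^D_\de(t),\phi\rangle^2&\ls\int_0^1\|P_s|\phi|\|^2_{L^2}\dd s,\label{e:G1}\\
\E\langle Z^D_\de(t+h)-Z^D_\de(t),\phi\rangle^2&\ls h\|\phi\|_{L^2}^2,\label{e:G2}\\
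\E\langle Z^D_\de(t)-Z^D_0(t),\phi\rangle^2&\ls\de^2\int_0^1\|\nabla P^D_s\phi\|^2_{L^2}\dd s\le\de^2\|\phi\|^2_{L^2}.\label{e:G3}
\end{align}
All three follow from It\^o's isometry. For \eqref{e:G1} we use $p^D\le p$. For \eqref{e:G2} we use the spectral theorem and $\int_0^\infty e^{-2\lambda s}(1-e^{-\lambda h})^2\dd s\le h$. For \eqref{e:G3} we use $H^1_0(D)\subseteq H^1(\T)$ and the energy identity.

If $\phi$ is a translate of the kernel of $\Delta_j$, the right side of \eqref{e:G1} is $\ls2^j$, and $\|\phi\|^2_{L^2}\ls2^{3j}$. Interpolation of the three bounds, the equivalence of Gaussian moments, Besov embedding and Kolmogorov's criterion give \eqref{e:lin1}. For $\de>0$, our version of $Z^D_\de$ is already continuous in time. We apply \eqref{e:lin1} with $\be=\al$ to $D$ and to $\T$. This controls $N=\|H_\de\|_{C^\theta([0,1],\B^{-\al})}$, and hence the part \eqref{e:norm1} of the norms in \eqref{e:lin2}.

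\smallskip
\emph{Step 2.} For $z=(r,t,h,x)$ with $0<h\le r^2\le t/2$, let
\[
\Gamma_\de(z)=P_{r^2}\square_hH_\de(t)(x),\qquad\sigma(z)=r^{5/4}M^r_{\al+5/4}(t,x)\ge r^{5/4}.
\]
The semigroup property gives
\[
\square_hH_\de(t)=\int_{t-h}^t(P_{t-s}-P^D_{t-s})\,\xi_\de(\mathrm ds)+(P_h-P^D_h)Z^D_\de(t-h).
\]
We test this against $p_{r^2}(x-\cdot)$. By \eqref{e:G1} and Lemma~\ref{l:green},
\[
\E\,\Gamma_\de(z)^2\ls\Big(hr^{-3}+\int_0^1(s+r^2)^{-3/2}\dd s\Big)(r^2M_2^r)^2\ls r^{-1}(r^2M^r_2)^2 .
\]
Since $\al+\frac54\le2$, we have $r^2M^r_2\le r^\al\sigma$. So $\Gamma_\de/\sigma$ is a centred Gaussian field with standard deviation $\ls r^{\al-1/2}$.

\smallskip
\emph{Step 3.} For each $n\ge0$, choose a net of mesh $2^{-5n/\theta}$ in the set of $z$ with $r\in(2^{-n-1},2^{-n}]$. It can be taken to have $O(2^{30n/\theta})$ points. For $p$ large, the supremum of $|\Gamma_\de|/\sigma$ over the union of these nets has $p$-th moment
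\[
\ls\sum_n2^{30n/\theta}\,2^{-np(\al-1/2)}\ls1 .
\]
When $z$ is moved to the nearest point of its net, $\sigma$ changes by a bounded factor, by \eqref{e:temperate}. By the smoothing of $P_{r^2}$, the value of $\Gamma_\de$ changes by at most a constant times $Nr^{-3}2^{-5n}\ls N\sigma$. This proves the first bound in \eqref{e:lin2}.

By Step 2 and \eqref{e:G3}, the standard deviation of $(\Gamma_\de-\Gamma_0)/\sigma$ is $\ls r^{\al-1/2}\wedge\de r^{-3}$. This is at most $(\de r)^{\theta'}$ for some $\theta'>0$. The same argument now gives the second bound in \eqref{e:lin2}, after decreasing $\theta$.
\end{proof}

\section{A priori estimate on the remainder}\label{s:cubic}

This section is again deterministic. We use the sign of the cubic term to prove a bound of the form introduced in \cite{Moinat}. The new feature is that the distance to $\partial D$ does not appear.

\begin{thm}\label{t:apriori}
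There exists $C<\infty$, depending only on $m$ and $\al$, such that the following holds. Let $D\subseteq\T$ be open, let $K\ge1$, and let $\bZ$ and a bounded function $\Lambda$ satisfy $\|\bZ\|\le K$ and $\|\Lambda-Z\|_{5/4}\le K$ on $[0,1]$. Let $O=B(x_0,r_0)$ with $r_0\le\frac12$. If $f$ solves the Dirichlet problem with source $\cN(\Lambda+f)$ on $(0,1]\times O$, then on this set
\begin{equation}\label{e:apriori}
|f(t,x)|\le C\max\Big\{K^8,\ \frac1{\sqrt t},\ \frac1{r_0-|x-x_0|}\Big\}.
\end{equation}
If $f$ solves this problem on $[0,1]\times O$ and $f(0)=0$, then the term $1/\sqrt t$ can be omitted.
\end{thm}

We first explain how Theorem~\ref{t:local} applies to $f$. Take a ball $B\Subset O$ and a time interval $[t_0,t_0+T]$ on which $f$ is defined. With the origin of time moved to $t_0$, put
\begin{equation}\label{e:restart}
D'=D\cap B,\qquad g=\cH^{D'}(f\mathbf 1_{\overline B}),\qquad R^*=\cI^{D'}\cN(\Lambda+f).
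\end{equation}
By \eqref{e:mild}, $f=g+R^*$ in $B$. The operator $\cI^{D'}$ only sees values in $D'$. Hence $R^*$ is the bounded solution of \eqref{e:fix} for the domain $D'$ and the datum $\Lambda+g$. The bound $\|\Lambda-Z\|_{5/4}\le K$ remains true for $D'$ and for the new origin of time.

\begin{lem}\label{l:decay}
There exist $c_1\in(0,1)$ and $C_1<\infty$ such that the following holds in the setting of Theorem~\ref{t:apriori}. Let $N\ge C_1K^8$ and $B=B(x,C_1/N)\Subset O$. Assume that $t>N^{-2}$, or that we are in the case $f(0)=0$. If $|f|\le N$ on $[(t-N^{-2})_+,t]\times\overline B$, then $|f(t,x)|\le(1-c_1)N$.
\end{lem}

\begin{proof}
Let $C_0\ge1$ be at least twice the constant in Proposition~\ref{p:heat}(2). For a small $\eta\le\eta_0$ to be fixed below, set
\[
\ell=\frac\eta{C_0N},\qquad A=C_0\ell^\al N=\eta\ell^{\al-1},\qquad t_0=(t-\ell^2)_+ ,
\]
and use \eqref{e:restart} on $[t_0,t]$. Then $|g|\le N$ and $\|g\|_{5/4}\le A/2$. If $C_1$ is large in terms of $\eta$, we have
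\[
K\le\eta^4A,\qquad K^3\ell^{2/5}\le\eta^4,\qquad\bP_x[\tau_B\le\ell^2]\le\tfrac1{100}.
\]
Theorem~\ref{t:local}(2) therefore gives
\begin{equation}\label{e:expand}
\big|f-g+\cI^{D'}(g^3)\big|(t,x)\le CC_0\eta^4N .
\end{equation}
Note that $|\cI^{D'}(g^3)|\le\ell^2N^3\le\eta^2N$. If $|g(t,x)|\le\frac{99}{100}N$, the conclusion follows for small $\eta$. This covers the case $t\le\ell^2$, because then $f(t_0)=0$ and $|g(t,x)|\le N\,\bP_x[\tau_B\le\ell^2]$.

It remains to treat $t>\ell^2$ and $g(t,x)>\frac{99}{100}N$, the negative case being symmetric. The process
\[
\mathsf m_s=g(t-s\wedge\tau_{D'},W_{s\wedge\tau_{D'}}),\qquad 0\le s\le\ell^2,
\]
is a martingale under $\bP_x$, bounded by $N$. Markov's inequality for $N-\mathsf m_s$ gives $\bP_x[\mathsf m_s\le N/2]\le\frac2{100}$. If $\tau_{D'}\le s$ and $\tau_B>\ell^2$, then $\mathsf m_s=0$ by the Dirichlet condition. Hence with probability at least $\frac{97}{100}$, both $\mathsf m_s>N/2$ and $s<\tau_{D'}$. It follows that
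\[
\cI^{D'}(g^3)(t,x)=\int_0^{\ell^2}\bE_x[\mathsf m_s^3;\,s<\tau_{D'}]\dd s\ge\Big(\frac{97}{800}-\frac3{100}\Big)\ell^2N^3\ge\frac{\eta^2N}{12C_0^2}.
\]
For $\eta$ small, \eqref{e:expand} now gives $0\le f(t,x)\le\big(1-\frac{\eta^2}{24C_0^2}\big)N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:apriori}]
Let $N_0$ be the right side of \eqref{e:apriori} at a point $z_0$, without the term $1/\sqrt t$ in the case $f(0)=0$. Suppose that $|f(z_0)|>N_0$, and let $N_k=(1-c_1)^{-k}N_0$. If $|f(z_k)|>N_k$, then Lemma~\ref{l:decay} with $N=N_{k+1}$ provides a point $z_{k+1}$ with $|f(z_{k+1})|>N_{k+1}$. It lies within $C_1/N_{k+1}$ of $z_k$ in space, and at most $N_{k+1}^{-2}$ earlier in time. These steps add up to at most $C_1/(c_1N_0)$ in space and $1/(c_1N_0^2)$ in time. For $C$ large, the lemma is thus applicable at every step, and the points $z_k$ stay in a compact subset of the domain of $f$. This contradicts the local boundedness of $f$.
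\end{proof}

\section{Conclusion}\label{s:conc}

We return to a general $\M$ and prove Theorem~\ref{t:main}. All estimates in this section are uniform in $\M$, $D$ and $x_0$.

Fix $x_0\in\M$ and write $B_k=B(x_0,k/10)$. We identify the cube $x_0+[-1,1)^3$ with $\T$, and call this the \emph{chart} at $x_0$. The restriction of $\xi$ to the cube is a white noise on $\R\times\T$, whose regularisation agrees with $\xi_\de$ on $B_9$. Let $\bZ_\de$, $Z^{\td D}_\de$ and $H_\de$ be built on $\T$ from this noise and from the open set $\td D=D\cap B_4$. For bounded $X_0$, let $\td X_0$ be its product with a fixed smooth cutoff, equal to one on $B_4$ and supported in $B_5$. The errors made in passing to the chart are
\[
Q_\de=Z^D_\de-Z_\de^{\td D},\qquad Q^{X_0}=P^D_\cdot X_0-P^{\td D}_\cdot\td X_0 .
\]
We write $|Q|_*$ for the supremum of $|Q|$ over $[0,1]\times B_2$.

\begin{lem}\label{l:chart}
The functions $Q_\de$ and $Q^{X_0}$ solve the Dirichlet problem with source zero on $[0,1]\times B_4$, and vanish there at time zero. We have $|Q^{X_0}|_*\ls\|X_0\|_{\B^{-\al}}$. For every $p<\infty$, we have $\E|Q_\de|_*^p\ls1$, and $\E|Q_\de-Q_{\de'}|^p_*\to0$ as $\de,\de'\to0$.
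\end{lem}

\begin{proof}
The function $Z^\M_\de-Z^\T_\de$ solves the heat equation in $B_9$. The other terms in $Q_\de$ and $Q^{X_0}$ satisfy \eqref{e:mild} with $F=0$ by the strong Markov property. This proves the first claim. For a starting point in $B_2$, the time and place of exit from $B_3$ have a bounded joint density. Hence \eqref{e:mild} gives, for $Q$ equal to $Q_\de$, $Q_\de-Q_{\de'}$ or $Q^{X_0}$,
\begin{equation}\label{e:poisson}
|Q|_*\ls\int_0^1\int_{\partial B_3}|Q(t,y)|\dd y\dd t .
\end{equation}
For $Q^{X_0}$ we conclude by Lemma~\ref{l:initial}.

For $y\in\partial B_3$ and $s\le1$, let $q_s=p^D_s(y,\cdot)-p^{\td D}_s(y,\cdot)$. By \eqref{e:hunt} and symmetry,
\[
0\le q_s\le p_s(\cdot-y)-p_s^{B_4}(\cdot,y)\ls1 .
\]
As $\|q_s\|_{L^1}\le1$, we get $\|q_s\|_{L^2}\ls1$. Also $\|\nabla q_s\|_{L^2}\ls s^{-5/4}$ by the proof of Lemma~\ref{l:initial}. Thus the Gaussian variable $Q_\de(t,y)$ has variance $\ls1$, and $(Q_\de-Q_{\de'})(t,y)$ has variance
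\[
\ls\int_0^11\wedge\big((\de+\de')^2s^{-5/2}\big)\dd s,
\]
which tends to zero. We conclude by \eqref{e:poisson}.
\end{proof}

We define
\begin{align*}
K_\de(x_0)&=1+\|\bZ_\de\|+\|H_\de\|_{5/4}+|Q_\de|_*,\\
\mathfrak d_{\de,\de'}(x_0)&=\|\bZ_\de-\bZ_{\de'}\|+\|H_\de-H_{\de'}\|_{5/4}+|Q_\de-Q_{\de'}|_* .
\end{align*}
By \eqref{e:diagrams}, Theorem~\ref{t:linear} and Lemma~\ref{l:chart}, for every $p<\infty$,
\begin{equation}\label{e:K}
\E[K_\de(x_0)^p]\ls1,\qquad\mathfrak d_{\de,\de'}(x_0)\xrightarrow[\de,\de'\to0]{}0\ \text{ in probability}.
\end{equation}

Let $X_\de$ be a solution on $(0,1]\times B_5$. We apply Theorem~\ref{t:apriori} in the chart, with $O=B_2$, $\Lambda=Z^{\td D}_\de$ and $f=X_\de-Z^D_\de+Q_\de$. In view of \eqref{e:datum}, we obtain
\begin{equation}\label{e:bound1}
|X_\de-Z^D_\de|\ls t^{-1/2}+K_\de(x_0)^8\qquad\text{on }(0,1]\times\overline B_1 .
\end{equation}
If $X_\de$ has a bounded initial condition $X_0$, we can instead take
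\begin{equation}\label{e:chartdata}
\Lambda=Z^{\td D}_\de+P_\cdot^{\td D}\td X_0,\qquad f=R_\de+Q_\de+Q^{X_0}.
\end{equation}
Then $f(0)=0$, and so
\begin{equation}\label{e:bound2}
|f|+|R_\de|\ls\big(K_\de(x_0)+\|X_0\|_{\B^{-\al}}\big)^8\qquad\text{on }[0,1]\times\overline B_1 .
\end{equation}

The last lemma compares two solutions. As is usual in infinite volume (see for instance \cite{GH}), the decay of the influence of distant regions has to beat the slow growth of the noise. Let $\mathcal G$ be a maximal $\frac1{20}$-separated subset of $\M$, and let $\mathcal G_n=\mathcal G\cap B(x_0,n+1)$. This set has $O(n^3)$ elements.

\begin{lem}\label{l:stab}
Let $n\ge2$. Let $X_\de$ and $X'_{\de'}$ be solutions on $[0,1]\times B(x_0,n+2)$, with bounded initial conditions $X_0,X_0'$ and remainders $R_\de,R'_{\de'}$. Assume that for every $y\in\mathcal G_n$,
\[
K_\de(y)+K_{\de'}(y)+\|X_0\|_{\B^{-\al}}+\|X'_0\|_{\B^{-\al}}\le K,\qquad\mathfrak d_{\de,\de'}(y)+\|X_0-X_0'\|_{\B^{-\al}}\le\mathfrak d .
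\]
Then, for some $C_K$ depending only on $K$, $m$ and $\al$,
\[
\sup_{[0,1]\times B(x_0,1)}|R_\de-R'_{\de'}|\le C_K\mathfrak d+2^{-n}\exp(CK^{48}).
\]
\end{lem}

\begin{proof}
Write $J=|R_\de-R'_{\de'}|$ and $\ell=cK^{-24}$, with $c$ small. Let $|x-x_0|\le n-1$ and $B=B(x,\frac1{20})$. We work in the chart at a point of $\mathcal G_n$ within distance $\frac1{20}$ of $x$. We apply \eqref{e:restart} to both solutions, with the data \eqref{e:chartdata}, on an interval $I_0=[t_0,(t_0+\ell^2)\wedge1]$.

By \eqref{e:datum} and \eqref{e:bound2}, we can take $A=CK^8$ in Theorem~\ref{t:local}. Since $1-\al>\frac13$, condition \eqref{e:small} holds for any given $\eta$ once $c$ is small. Let $e=\sup_{I_0\times\overline B}|f-f'|$. Then $\|g-g'\|_{5/4}\ls\ell^\al e$, so Theorem~\ref{t:local}(1) shows that the two functions $R^*$ differ by at most $C\eta^2e+C_K\mathfrak d$. Moreover, for $t\in I_0$,
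\[
|g-g'|(t,x)\le\sup_{\overline B}|f-f'|(t_0)+e\,\bP_x[\tau_B\le\ell^2].
\]
Finally, $|f-f'|$ and $J$ differ by at most $C\mathfrak d$. Choosing $\eta$ and then $c$ small, we get
\begin{equation}\label{e:step}
J(t,x)\le\sup_{\overline B}J(t_0)+\tfrac14\sup_{I_0\times\overline B}J+C_K\mathfrak d\qquad(t\in I_0).
\end{equation}

Let $e_k$ be the supremum of $2^{-|x-x_0|}J(t,x)$ over $t\le k\ell^2\wedge1$ and $|x-x_0|\le n$. It is finite, and $e_0=0$. We use \eqref{e:step} when $|x-x_0|\le n-1$, and \eqref{e:bound2} otherwise. This gives
\[
e_{k+1}\le2e_k+\tfrac12e_{k+1}+C_K\mathfrak d+C2^{-n}K^8 .
\]
The result follows after $\lceil\ell^{-2}\rceil$ iterations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Statement (1) follows from \eqref{e:K} and \eqref{e:bound1}, used with $\al=\frac35$. For the other statements, note that by \eqref{e:K} and a union bound,
\begin{equation}\label{e:growth}
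\mathbb P\Big[\max_{y\in\mathcal G_n}K_\de(y)>n^{1/100}\Big]\ls n^{-2}.
\end{equation}
If $K=O(n^{1/100})$, the last term in Lemma~\ref{l:stab} tends to zero as $n\to\infty$.

\smallskip
\emph{Step 1.} Fix $\de$. Almost surely, the event in \eqref{e:growth} occurs for only finitely many $n$. Lemma~\ref{l:stab} with $\mathfrak d=0$ then gives uniqueness. For existence, let $D_n=D\cap B(x_0,n)$. The equation
\[
R^n=\cI^{D_n}\cN(Z^D_\de+P_\cdot^DX_0+R^n)
\]
has bounded data on $D_n$, and its non-linearity has the sign of $-R^n$ when $|R^n|$ is large. It therefore has a bounded solution on $[0,1]$, by Picard iteration and the maximum principle. This yields solutions of \eqref{e:eq} on $[0,1]\times B(x_0,n)$. By Lemma~\ref{l:stab} they converge locally uniformly, and the limit is a solution on $[0,1]\times\M$.

The same lemma shows that $X_0\mapsto R_\de$ is uniformly continuous on bounded sets, for the norm of $\B^{-\al}$ and for locally uniform convergence. It thus extends to $\B^{-\al}$. So does $P^D_tX_0$, by Lemma~\ref{l:initial}. The bounds \eqref{e:bound1} and \eqref{e:bound2} and Lemma~\ref{l:stab} are preserved.

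\smallskip
\emph{Step 2.} Fix $A$, and apply Lemma~\ref{l:stab} with $X_0=X_0'$ of norm at most $A$, and $K=2n^{1/100}+2A$. By \eqref{e:growth}, outside an event of probability $O(n^{-2})$, we have for all such $X_0$
\[
\sup_{[0,1]\times B(x_0,1)}|R_\de-R_{\de'}|\le C_K\max_{y\in\mathcal G_n}\mathfrak d_{\de,\de'}(y)+2^{-n}\exp(CK^{48}).
\]
We choose $n$ large, and then $\de,\de'$ small. By \eqref{e:K}, the family $(R_\de)$ is Cauchy in probability, with the uniformity claimed in (2). Along a subsequence, it converges almost surely for every $A$ and on every bounded set. The limit $R$ is therefore locally bounded and continuous in $X_0$. The limits of $\bZ_\de$, $H_\de$ and $Q_\de$ do not depend on $\rho$. The same comparison, applied to two mollifiers, shows that $R$ does not depend on $\rho$ either.

\smallskip
\emph{Step 3.} We have $\chi Z^D_\de=\chi Z^{\td D}_\de+\chi Q_\de$. By Theorem~\ref{t:linear} and Lemma~\ref{l:chart}, this converges in the sense stated in (3), with uniformly bounded moments. We pass to the limit in \eqref{e:bound1} along the subsequence of Step 2. This gives \eqref{e:main1} for $X$, with $\mathcal K=C\liminf K_\de(x_0)^8$, and the moments of $\mathcal K$ are bounded by Fatou's lemma. Since $L^\infty$ embeds into $\B^{-\be}$, the bound \eqref{e:main3} follows.
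\end{proof}

\appendix
\section{Products and commutators in the weighted spaces}\label{s:app}

Here we prove the multilinear estimates used in Section~\ref{s:local}, in the setting of Section~\ref{s:spaces}. The functions $u,u_1,u_2,U$ are bounded, and $c,c'\in C([0,T],C^\infty(\T))$. All paraproducts below are then bounded functions. Estimates involving $M_a=M_a^0$ are meant almost everywhere, which suffices for Proposition~\ref{p:heat}.

We write $r_j=2^{-j}$. There is $\kappa>0$ such that for $r=r_j$, $0\le s\le r^2$ and $h\in[0,1]$, the Fourier multipliers
\begin{equation}\label{e:kernels}
S_jP_{-s},\qquad r\nabla S_j,\qquad e^{\kappa h/r^2}\Delta_jP_{h-s}
\end{equation}
have kernels bounded by $C_nr^{-3}(1+|y|/r)^{-n}$ for every $n$. This follows by scaling, as in \cite[Lemma 2.4]{BCD}. It remains true, with a smaller $\kappa$, if $\Delta_j$ is replaced by a smooth cutoff to a larger annulus. By \eqref{e:temperate}, if $t'\ge t/2$, such an operator maps a function bounded by $M^r_a(t',\cdot)$ to a function $\ls M^r_a(t,\cdot)$.

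\begin{lem}[Littlewood--Paley blocks]\label{l:blocks}
Let $\|u\|_\ga\le1$. For every $j$, with $r=r_j$,
\begin{equation}\label{e:blocks}
|S_ju|\ls M^r_\al,\qquad|\Delta_ju|\ls r^\ga M^r_{\al+\ga}.
\end{equation}
For $0<\be<\ga$,
\begin{equation}\label{e:tail}
|u|\ls M_\al,\qquad\sum_{j\ge-3}r_j^{-\be}|u-S_ju|\ls M_{\al+\be}.
\end{equation}
If $\ga<1$, $4r^2\le t$ and $0\le h\le t/2$, then
\begin{equation}\label{e:osc}
|S_ju(t-h,y)-S_ju(t,x)|\ls\Big(1+\frac h{r^2}+\frac{|x-y|}r\Big)^6r^\ga M^r_{\al+\ga}(t,x).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{e:norm1} and \eqref{e:kernels}, $|S_ju(t)|\ls(r\wedge\sqrt t)^{-\al}$ for every $j$. This proves \eqref{e:blocks} when $4r^2>t$. Otherwise, let $n=\lfloor t/(2r^2)\rfloor$ and write
\[
\Delta_ju(t)=\sum_{i=0}^{n-1}\Delta_jP_{ir^2}\,\square_{r^2}u(t-ir^2)+\Delta_jP_{nr^2}u(t-nr^2).
\]
By \eqref{e:norm2} and \eqref{e:kernels}, the $i$-th term is $\ls e^{-\kappa i}r^\ga M^r_{\al+\ga}(t,\cdot)$. The last term is $\ls e^{-\kappa n}r^{-\al}\ls r^\ga t^{-(\al+\ga)/2}$. This bounds $\Delta_ju$. Let $j_0$ be the first index with $4r_{j_0}^2\le t$. Then
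\[
|S_ju|\le|S_{j_0}u|+\sum_{j_0\le i<j}|\Delta_iu|\ls t^{-\al/2}+\bE_x\sum_ir_i^\ga(d_r\vee r_i)^{-\al-\ga}\ls M^r_\al .
\]

Since $S_ju\to u$ almost everywhere, we get $|u|\ls M_\al$. In \eqref{e:tail}, the terms with $j<j_0$ therefore contribute $\ls t^{-\be/2}M_\al$. The other terms contribute
\[
\ls\sum_{i\ge j_0}r_i^{-\be}|\Delta_iu|\ls\bE_x\sum_ir_i^{\ga-\be}(d_0\vee r_i)^{-\al-\ga}\ls M_{\al+\be}.
\]

If $\ga<1$, then \eqref{e:blocks} and $\nabla\Delta_i=\nabla S_{i+2}\Delta_i$ give
\[
|\nabla S_ju|\ls\sum_{i<j}r_i^{\ga-1}M^{r_i}_{\al+\ga}\ls r^{\ga-1}M^r_{\al+\ga}.
\]
Put $\sigma=r^\ga M^r_{\al+\ga}(t,x)$. By \eqref{e:temperate}, for $t'\in[t/2,t]$,
\[
|S_ju(t',y)-S_ju(t',x)|\ls(1+|x-y|/r)^6\sigma .
\]
In particular $|(P_s-1)S_ju(t')|(x)\ls\sigma$ for $s\le r^2$. By \eqref{e:norm2}, also $|S_j\square_su(t')|(x)\ls\sigma$. So a time step of length at most $r^2$ within $[t/2,t]$ changes $S_ju(\cdot,x)$ by $\ls\sigma$. Adding $\lceil h/r^2\rceil$ such steps proves \eqref{e:osc}.
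\end{proof}

\begin{prop}[product estimates]\label{p:products}
Let $\be>0$, let $\sup_t\|c(t)\|_{\B^{-\be}}\le1$, and let $u,u_1,u_2$ have norm $\|\cdot\|_\ga$ at most one.
\begin{enumerate}
\item We have $[c]_{\be,0}+[u\prec c]_{\be,\al}\ls1$.
\item If $\be>\ga$, then $[u\succ c]_{\be-\ga,\al+\ga}\ls1$.
\item If $\be<\ga$, then $|u\succcurlyeq c|\ls M_{\al+\be}$.
\item If $\be<\ga$, then $cu_1u_2=F+F'$, with $F,F'$ bounded, $[F]_{\be,2\al}\ls1$ and $|F'|\ls M_{2\al+\be}$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $F_j$ has spectrum in $\{\frac1{12}2^j\le|\cdot|\le\frac{10}32^j\}$, and that $|F_j|\le r_j^{-\be'}M^{r_j}_a$ with $\be'>0$. By \eqref{e:kernels} and \eqref{e:temperate},
\[
|P_{r^2}F_j|\ls e^{-\kappa r^2/r_j^2}(1+r/r_j)^5\,r_j^{-\be'}M^r_a .
\]
Summing over $j$, we find $[\sum_jF_j]_{\be',a}\ls1$.

We have $|\Delta_jc|+|S_jc|\ls r_j^{-\be}$. By \eqref{e:blocks}, the observation above applies to $F_j=S_{j-1}u\,\Delta_jc$ and to $F_j=\Delta_ju\,S_{j-1}c$. This gives (1) and (2), the bound on $[c]_{\be,0}$ being standard. Statement (3) follows from \eqref{e:tail}, because $u\succcurlyeq c=\sum_j(u-S_{j-1}u)\Delta_jc$. For (4), we apply the observation to
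\[
F=\sum_jS_{j-2}u_1\,S_{j-2}u_2\,\Delta_jc .
\]
By \eqref{e:blocks} and \eqref{e:tail}, the remainder satisfies
\[
|F'|\ls M_\al\sum_jr_j^{-\be}\big(|u_1-S_{j-2}u_1|+|u_2-S_{j-2}u_2|\big)\ls M_\al M_{\al+\be}\le M_{2\al+\be}.\qedhere
\]
\end{proof}

The last estimate is a pointwise substitute for the two commutator estimates used in \cite{CC,MW}.

\begin{prop}[commutator estimate]\label{p:com}
If $\|U\|_{1/4}\le1$, and $c(t),c'(t)$ have norm at most one in $\B^{-1-\eps}$ for all $t$, then
\[
\big|\cI(U\prec c)\circ c'-U\,(\cI c\circ c')\big|\ls M_{\al+2\eps}.
\]
\end{prop}

\begin{proof}
The expression to be bounded is $\sum_{|i-i'|\le1}E_i\,\Delta_{i'}c'$, where $E_i=\Delta_i\cI(U\prec c)-U\Delta_i\cI c$. Let $k_{i,h}$ be the kernel of $\Delta_iP_h$. Considering spectral supports, we see that $E_i(t,x)$ equals
\[
\sum_{|j-i|\le5}\int_0^t\!\int_{\R^3}k_{i,h}(x-y)\big(S_{j-1}U(t-h,y)-U(t,x)\big)\Delta_jc(t-h,y)\dd y\dd h .
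\]
By \eqref{e:kernels}, the commutator is therefore $\ls\sum_{j\ge-2}r_j^{-2\eps}O_j$, where, with $r=r_j$,
\[
O_j=r^{-5}\int_0^t\!\int_{\R^3}\frac{e^{-\kappa'h/r^2}}{(1+|x-y|/r)^{10}}\,|S_jU(t-h,y)-U(t,x)|\dd y\dd h
\]
for some $\kappa'>0$. Recall that $|S_jU(s)|\ls r^{-\al}+s^{-\al/2}$ and $|U|\ls M_\al$.

If $4r^2>t$, these bounds give $O_j\ls M_\al$. If $4r^2\le t$, they show that the range $h>t/2$ contributes
\[
\ls r^{-2}t\,e^{-\kappa't/(2r^2)}(r^{-\al}+M_\al)\ls\frac r{\sqrt t}M_\al .
\]
By \eqref{e:osc}, the range $h\le t/2$ contributes $\ls r^{1/4}M^r_{\al+1/4}+|U-S_jU|$.

We multiply by $r_j^{-2\eps}$ and sum over $j$. The terms containing $M_\al$ give $\ls t^{-\eps}M_\al\le M_{\al+2\eps}$. Since $2\eps<\frac14$, the remaining terms give $\ls M_{\al+2\eps}$, by \eqref{e:tail} and its proof.
\end{proof}

\end{document}
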